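# Generic Hadamard states have the Reeh–Schlieder property

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth globally hyperbolic spacetime, the Klein–Gordon field has a pure quasifree Hadamard state that is cyclic for the algebra of every non-empty open region. No analyticity, stationarity or mass condition is needed. This answers a question left open by Sanders in 2008. The property is Baire-generic among all Hadamard states, among the quasifree ones and among the pure quasifree ones. It holds in the graph topology, and also for the field along arbitrarily short segments of countably many prescribed worldlines. We prove a corresponding theorem for the Dirac field, and a criterion that requires no field equation or commutation relations.

## 1. Introduction

### 1.1 Previous results

A state has the *(full) Reeh–Schlieder property* if its GNS vector is cyclic for the algebra of every non-empty open region. The Minkowski vacuum has this property [RS]. In curved spacetime the physical states of a linear field are the Hadamard states, and the best previous results are as follows.

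- **Stationary spacetimes.** Ground and KMS states have the property, by Verch [V] in the ultrastatic vacuum case and Strohmaier [St] in general.
- **Analytic spacetimes.** Analytic Hadamard states have the property, by Strohmaier, Verch and Wollenberg [SVW]. Gérard and Wrochna [GW] constructed such states. Strohmaier and Witten [SW] developed the theory further and proved a timelike tube theorem.
- **General smooth spacetimes.** Sanders [S1, Ch. 5], [S2] obtained a Hadamard state of the massive scalar field that is cyclic for *one prescribed region*. For non-compact Cauchy surfaces he also obtained states with the full property, using [DM], but these need not be Hadamard. Dappiaggi [D] and Fewster [F2] extended the partial result.

Sanders asked whether Hadamard states with the full property exist in general [S1, §5.6 and Ch. 6], and how many Hadamard states have it [S2, §5]. To my knowledge both questions have remained open. We answer them here.

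### 1.2 Setting

Let $M$ be a connected smooth globally hyperbolic spacetime of dimension at least 2 and signature $(+,-,\dots,-)$. Let $P=\Box+V$ with $V$ real and smooth. Write $E^+,E^-$ for the retarded and advanced Green operators, $E=E^--E^+$, and $E(f,h)=\int f\,Eh\,d\mathrm{vol}$. Put $\mathcal D=C_0^\infty(M,\mathbb C)$.

The unital $*$-algebra $\mathcal A$ is generated by symbols $\Phi(f)$, linear in $f\in\mathcal D$, with
$$\Phi(f)^*=\Phi(\bar f),\qquad \Phi(Pf)=0,\qquad [\Phi(f),\Phi(h)]=iE(f,h).$$
The GNS vector of a state $\omega$ is $\Omega$, and we omit the representation from the notation. The *graph topology* on $\mathcal A\Omega$ is given by the seminorms $\Xi\mapsto\|A\Xi\|$, $A\in\mathcal A$.

Our Fourier convention is $\hat u(\xi)=u(e^{-i\xi\cdot x})$. A state is *Hadamard* [R] if its $n$-point functions $\omega_n$ are distributions and
$$WF(\omega_2)=\mathcal C:=\{(x,-\xi;y,\eta):\ \xi\ne0\text{ future null},\ (x,\xi)\sim(y,\eta)\},$$
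where $\sim$ means lying on the same orbit of the geodesic flow. Let
$$\mathsf H\supset\mathsf H_{\rm q}\supset\mathsf H_{\rm pq}$$
be the sets of Hadamard states, quasifree Hadamard states and pure quasifree Hadamard states. Quasifree states have zero one-point function, and we also regard them as states of the Weyl $C^*$-algebra.

Fix a reference Hadamard state with two-point function $w$ and GNS vector $\Omega_0$. Normal-ordered products are defined recursively by Wick's formula
$$\Phi(f_1)\cdots\Phi(f_r)=\sum_{\pi}\ \prod_{(i<j)\in\pi}w(f_i,f_j)\ \ {:}\prod_{l\text{ unpaired}}\Phi(f_l){:}\ , \tag{1}$$
where $\pi$ runs over the partial pairings of $\{1,\dots,r\}$. Let $\sigma_r^\omega$ be the kernel of $\omega({:}\Phi(f_1)\cdots\Phi(f_r){:})$.

Besides standard microlocal analysis [H, DH] and the theory of the Cauchy problem [BGP], we use three known facts.

- **(F1)** The set $\mathsf H_{\rm pq}$ is non-empty [FNW, G].
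- **(F2)** A state is Hadamard if and only if all $\sigma_r^\omega$ are smooth. This restates the smoothness of $\omega_2-w$ and of the truncated $r$-point functions for $r\neq2$ [S3, §§2 and 4]; see also [HR].
- **(F3)** A quasifree state is pure if and only if $\{\Phi(h)\Omega: h\text{ real}\}$ is norm dense in $\Phi(\mathcal D)\Omega$ [KW, Appendix A].

We give $\mathsf H$ the topology induced by the injection
$$\omega\mapsto(\sigma^\omega_r)_r\in\prod_r C^\infty(M^r).$$
By (1) and (F2), it does not depend on $w$. Convergence in this topology implies $C^\infty$ convergence, on compact sets, of the expected stress tensor and of all expected Wick polynomials.

### 1.3 New results

For an open set $S$, let $\mathcal L_S=C_0^\infty(S,\mathbb C)$. If instead $S$ is an open segment of a smooth timelike curve, the field can be restricted to $S$ and smeared along it. The resulting operators are the $\Phi(f)$ with $f$ in a subspace $\mathcal L_S\subset\mathcal D$, constructed in §3.2. In both cases, $\mathcal A(S)$ is the unital algebra generated by $\Phi(\mathcal L_S)$.

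**Theorem 1.** Fix a countable family of smooth timelike curves in $M$. Let $S$ range over all non-empty open subsets of $M$ and all non-empty open segments of these curves. Let $X$ be $\mathsf H$, $\mathsf H_{\rm q}$ or $\mathsf H_{\rm pq}$. Then $X$ is a non-empty Polish space, and it contains a dense $G_\delta$ set of states with the following properties.

(a) For every $S$, the space $\mathcal A(S)\Omega$ is dense in $\mathcal A\Omega$ in the graph topology. In particular, the state has the full Reeh–Schlieder property.

(b) If $X=\mathsf H$, then for every $S$ the vectors $\Phi(f)\Omega$, $f\in\mathcal L_S$, are already dense in the graph topology.

Sanders proved graph density for open sets in the Minkowski vacuum [S1, §5.5]. The worldline statement fails for that vacuum: the field on an inertial line only creates vectors invariant under the rotations and reflections fixing the line.

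**Corollary 2.** Every $M$ carries a pure quasifree Hadamard state whose GNS vector is cyclic for the von Neumann algebra of every non-empty open set, and separating whenever the causal complement of that set has non-empty interior. Such states can be found in the Fock representation of any given $\omega\in\mathsf H_{\rm pq}$, arbitrarily close to $\omega$ both in norm and in the topology of $\mathsf H$.

**Theorem 3.** Consider the Dirac field on an even-dimensional globally hyperbolic spin spacetime. The gauge-invariant quasifree Hadamard states, with the $C^\infty$ topology, contain a non-empty dense $G_\delta$ set of states that have the full Reeh–Schlieder property for the field algebra and for its even subalgebra. The same holds for the pure ones.

This proves the first conjecture of [S1, §5.6] for all regions at once. Together with [DM] it also gives the second. Section 6 contains a further result, Theorem 4, for general Wightman-type fields.

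**The idea.** The Hadamard condition provides, in every region, field modes of frequency $\lambda$ that annihilate the state up to an error $\rho=O(\lambda^{-\infty})$. We couple such a mode to an arbitrary distant observable with strength $\sqrt\rho$. This strength is $O(\lambda^{-\infty})$, so the perturbation is small in $C^\infty$. It is also much larger than $\rho$, so the distant observable can be recovered from the local mode.

The Baire argument is modelled on the theory of universal families and hypercyclic operators, which goes back to Birkhoff and MacLane; see [GE]. One-sided decay along worldlines is the mechanism behind Fewster's quantum inequalities [F1].

## 2. The space of Hadamard states

Fix an increasing sequence of compact sets $K_m$ whose interiors cover $M$. Fix a countable set $\mathcal G$ of real test functions which, for each $m$, contains a dense subset of the real test functions supported in $K_m$.

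**Lemma 5.** The spaces $\mathsf H$, $\mathsf H_{\rm q}$ and $\mathsf H_{\rm pq}$ are Polish.

*Proof.* Suppose that $\omega^j\in\mathsf H$ and that $\sigma_r^{\omega^j}$ converges in $C^\infty(M^r)$ for every $r$. By (1), $\omega^j(A)$ converges for every $A\in\mathcal A$. The limit is a state whose normal-ordered kernels are the smooth limits, so it is Hadamard. Thus $\mathsf H$ is closed in a separable Fréchet space.

Each evaluation $\omega\mapsto\omega(A)$ is continuous, so $\mathsf H_{\rm q}$ is closed in $\mathsf H$. By (F3), a state in $\mathsf H_{\rm q}$ is pure exactly when
$$\inf_{h\text{ real}}\|\Phi(ig-h)\Omega\|<1/l\qquad\text{for all }g\in\mathcal G,\ l\ge1.$$
These are countably many open conditions, and a $G_\delta$ subset of a Polish space is Polish. ∎

For real test functions define the continuous norm
$$|b|=\|b\|_{L^1}+w(b,b)^{1/2}.$$
The Cauchy–Schwarz inequality gives $|w(b,b')|\le|b||b'|$ and $|E(b,b')|\le2|b||b'|$. Put
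$$\mathcal B_m=\{\Phi(b_1)\cdots\Phi(b_r):\ 0\le r\le m,\ b_i\text{ real},\ \operatorname{supp}b_i\subset K_m,\ |b_i|\le1\},$$
$$q_m^\omega(A)=\sup_{B\in\mathcal B_m}\|BA\Omega\|.$$
The sets $\mathcal B_m$ increase, contain $1$, are $*$-invariant and together span $\mathcal A$. Also $\mathcal B_m\mathcal B_m\subset\mathcal B_{2m}$.

**Lemma 6.**

(a) For fixed $m$ and $A$, the function $\omega\mapsto q_m^\omega(A)$ is finite and continuous on $\mathsf H$.

(b) For fixed $m,r$ and real $b_i$ supported in a fixed compact set,
$$q_m^\omega(\Phi(b_1)\cdots\Phi(b_r))\le C\prod_i|b_i|,$$
with $C$ locally bounded in $\omega$.

(c) Left multiplication by any element of $\mathcal A$ is continuous for the family of seminorms $(q_m^\omega)_m$.

*Proof.* Apply (1) to $B\in\mathcal B_m$. Each factor $w(b_i,b_j)$ has modulus at most 1. Each $\sigma_l^\omega$ is integrated against a function supported in $K_m^l$ with $L^1$ norm at most 1. Hence $\sup_{B\in\mathcal B_m}|\omega(B)|<\infty$, and
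$$\sup_{B\in\mathcal B_m}|\omega(B)-\omega'(B)|\le C_m\sum_{l\le m}\sup_{K_m^l}|\sigma_l^\omega-\sigma_l^{\omega'}|.$$

For fixed $A$, each $A^*B^*BA$ is a linear combination of elements of one $\mathcal B_{m'}$, with coefficients independent of $B$. This gives (a). After normalising the $b_i$ it also gives (b).

For (c), each $BA$ is likewise such a combination, so $q_m^\omega(AA')\le C_A\,q^\omega_{m'}(A')$. ∎

The $q_m^\omega$ dominate the graph seminorms, so it suffices to prove density for them. They also dominate the graph seminorms of the Borchers–Uhlmann algebra used in [S1]. Indeed, localisation and Fourier series express every test function on $M^r$ as an absolutely convergent combination of tensor products from a bounded set of test functions.

The following automorphisms will be used to perturb states.

**Lemma 7.** Fix an integer $n\ge0$. For $s\in\mathbb R$ and real $k\in\mathcal D$, the formula
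$$\alpha_{s,k}(\Phi(f))=\Phi(f)+sE(f,k)\,\Phi(k)^n \tag{2}$$
defines a $*$-automorphism of $\mathcal A$ that fixes $\Phi(k)$. If $\omega\in\mathsf H$, then $\omega\circ\alpha_{s,k}\in\mathsf H$. This state depends continuously on $(s,k)$ when $k$ is supported in a fixed compact set. For $n=1$, composition with $\alpha_{s,k}$ preserves $\mathsf H_{\rm q}$ and $\mathsf H_{\rm pq}$.

*Proof.* Formula (2) respects linearity, the involution and the field equation. Since
$$[\Phi(f),\Phi(k)^n]=inE(f,k)\Phi(k)^{n-1},$$
the two cross terms in the commutator of $\alpha_{s,k}\Phi(f)$ and $\alpha_{s,k}\Phi(h)$ cancel. As $E(k,k)=0$, the element $\Phi(k)$ is fixed and $\alpha_{-s,k}$ is the inverse.

Expand $\prod_{i=1}^r\bigl(\Phi(f_i)+sE(f_i,k)\Phi(k)^n\bigr)$ and apply (1) to each monomial. Let $R(f_1,\dots,f_r)$ be the sum of the terms in which no $\Phi(f_i)$ is paired with another $\Phi(f_j)$. Sorting all terms by the pairs formed among the $\Phi(f_i)$ gives
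$$\alpha_{s,k}(\Phi(f_1)\cdots\Phi(f_r))=\sum_\pi\prod_{(i<j)\in\pi}w(f_i,f_j)\ R(f_l:\ l\text{ unpaired}).$$
Comparison with (1) and induction on $r$ show that
$$\alpha_{s,k}({:}\Phi(f_1)\cdots\Phi(f_r){:})=R(f_1,\dots,f_r).$$

Therefore $\sigma_r^{\omega\circ\alpha_{s,k}}(x_1,\dots,x_r)$ is a polynomial in
$$s,\quad w(k,k),\quad (Ek)(x_i),\quad w(x_i,k),\quad w(k,x_i),$$
and the functions $\sigma_l^\omega$ with some arguments integrated against $k$. Both covectors in $WF(w)$ are non-zero, so $w$ maps $\mathcal D$ continuously to $C^\infty(M)$ in either argument. All these expressions are thus smooth and depend continuously on $(s,k)$.

For $n=1$, the automorphism is induced by the real linear bijection $f\mapsto f+sE(f,k)k$. It therefore preserves quasifreeness and the criterion (F3). ∎

## 3. Local approximate annihilators

Call a quantity *rapid* in $\lambda$ if it is $O(\lambda^{-N})$ for every $N$ as $\lambda\to\infty$.

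**Definition.** A complex subspace $\mathcal L\subset\mathcal D$ is *admissible* if there are $f_j\in\mathcal L$ and $\lambda_j\to\infty$ such that:

- **(A1)** the $f_j$ are supported in one compact set, and each of their $C^r$ norms grows at most polynomially in $\lambda_j$;
- **(A2)** $\|\Phi(f_j)\Omega\|$ is rapid for every Hadamard state, and $E(f_j,g)$ is rapid for every $g\in\mathcal D$;
- **(A3)** $iE(f_j,\bar f_j)\ge\lambda_j^{-N}$ for some $N$.

Note that
$$iE(f,\bar f)=\|\Phi(\bar f)\Omega_0\|^2-\|\Phi(f)\Omega_0\|^2. \tag{3}$$
So if a family satisfies (A1) and (A2), and $\|\Phi(\bar f)\Omega_0\|$ is not rapid on it, then a sequence from the family satisfies (A3).

### 3.1 Open sets

**Lemma 8.** For every non-empty open set $O$, the space $\mathcal L_O$ is admissible.

*Proof.* Take $p\in O$, a future null covector $\zeta\neq0$ at $p$, and a chart in $O$ around $p$ on which $\partial_0$ is future timelike. Non-zero future causal covectors over the chart have positive zeroth component. Choose $c>0$ so that $\zeta$ lies in the interior of
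$$\Gamma=\{\xi:\xi_0\ge c|\xi|\}.$$
Take a real cutoff $\chi$ in the chart with $\chi(p)\ne0$. For $\xi\in\Gamma$, put $f_\xi=\chi e^{i\xi\cdot x}$ and $\lambda=|\xi|$.

Condition (A1) is clear, and $E(f_\xi,g)$ is rapid because $Eg$ is smooth. The number $\|\Phi(f_\xi)\Omega\|^2$ is the Fourier transform of $(\chi\otimes\chi)\omega_2$ at $(\xi,-\xi)$. The second covector of every point of $\mathcal C$ is future directed, so this is rapid on $\Gamma$ [H, Proposition 8.1.3]. This proves (A2).

Suppose that $\|\Phi(\bar f_\xi)\Omega_0\|$ were also rapid on $\Gamma$. The Fourier transform of $(\chi\otimes\chi)w$ at $(-\xi,\eta)$ equals
$$\langle\Phi(\bar f_\xi)\Omega_0,\Phi(\bar f_\eta)\Omega_0\rangle.$$
It would then decrease rapidly on $(-\Gamma)\times\Gamma$, contradicting $(p,-\zeta;p,\zeta)\in WF(w)$. Now use (3). ∎

For a Hadamard state and any vector $\Xi$ in its GNS space, $u=\langle\Xi,\Phi(\cdot)\Omega\rangle$ is a distributional solution of $Pu=0$. Its wave front set is therefore null. The proof of (A2) excludes $(p,-\zeta)$ for every future null $\zeta$, so
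$$WF\bigl(\langle\Xi,\Phi(\cdot)\Omega\rangle\bigr)\text{ consists of future null covectors.} \tag{4}$$

### 3.2 Worldlines

This subsection is needed only for the statements about curves.

Let $\gamma:I\to M$ be a future-directed smooth timelike curve on an open interval. No non-zero null covector annihilates $\dot\gamma$, so $\gamma^*u$ is defined for every distributional solution $u$. We construct a continuous linear map $L:C_0^\infty(I)\to\mathcal D$, commuting with conjugation, such that
$$u(L\chi)=(\gamma^*u)(\chi)\qquad\text{whenever }Pu=0. \tag{5}$$

Let $\nu=\gamma_*(\chi\,dt)$. Its wave front set is conormal to $\gamma$ and contains no null covector. Every inextendible null geodesic leaves $J^\pm(\operatorname{supp}\nu)$ in one direction. By propagation of singularities, $WF(E^\pm\nu)$ contains no null covector either. In particular, the solution $E\nu$ is smooth.

Fix a smooth real function $\theta$ that vanishes in the past of one Cauchy surface and equals 1 in the future of a later one. Then
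$$v=\theta E^-\nu+(1-\theta)E^+\nu$$
has compact support, and
$$L\chi:=\nu-Pv=-P(\theta E\nu)$$
is a test function. The map $L$ is continuous by the closed graph theorem. If $Pu=0$, the wave front sets allow $u$ to be paired with $\nu$ and with $Pv$, and $u(Pv)=(Pu)(v)=0$. This proves (5).

Applied to matrix elements of the field, (5) says that $\Phi(L\chi)=\int\chi(t)\Phi(\gamma(t))\,dt$. For a segment $S=\gamma(J)$ we set $\mathcal L_S=L\,C_0^\infty(J)$.

**Lemma 9.** For every non-empty open segment $S$, the space $\mathcal L_S$ is admissible.

*Proof.* Take a real $\chi\in C_0^\infty(J)$ equal to 1 near some $t_0$, and put $f_\lambda=L(\chi e^{i\lambda t})$. Continuity of $L$ gives (A1). By (5),
$$E(f_\lambda,h)=\int\chi(t)e^{i\lambda t}(Eh)(\gamma(t))\,dt, \tag{6}$$
which is rapid for each $h\in\mathcal D$.

For $u$ as in (4) we have $WF(\gamma^*u)\subset I\times(0,\infty)$. Hence $u(f_\lambda)=\widehat{\chi\gamma^*u}(-\lambda)$ is rapid as $\lambda\to+\infty$. So for each $N$ the set $\{\lambda^N\Phi(f_\lambda)\Omega:\lambda\ge1\}$ is weakly bounded, and therefore bounded. This proves (A2).

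Suppose that $\|\Phi(\bar f_\lambda)\Omega_0\|$ is rapid too. We have $\bar f_\lambda=f_{-\lambda}$, and for real $h$,
$$|E(f_\lambda,h)|\le\bigl(\|\Phi(f_\lambda)\Omega_0\|+\|\Phi(\bar f_\lambda)\Omega_0\|\bigr)|h|.$$
Fourier inversion in (6) then gives
$$\bigl|((Eh)\circ\gamma)^{(m)}(t_0)\bigr|\le C_m|h|\qquad\text{for all }m. \tag{7}$$

Let $\Sigma$ be a smooth spacelike Cauchy surface through $p=\gamma(t_0)$, given locally by $x^0=0$. Consider real smooth solutions $u$ whose Cauchy data are supported in a fixed small compact neighbourhood of $p$ in $\Sigma$. Each equals $Eh$ with $h=-P(\theta u)$, and $h$ depends continuously on the data. So $|h|$ is bounded by a constant times the $C^r$ norm of the data, for some fixed $r$. By (7), all the functionals $u\mapsto(u\circ\gamma)^{(m)}(t_0)$ have order at most $r$ in the data.

Extend $\dot\gamma$ to a vector field $Y$ near $p$. The coefficient of $\partial_0^2$ in $P$ does not vanish, so we can divide:
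$$Y^m=TP+D_0+D_1\partial_0.$$
Here $T,D_0,D_1$ have orders at most $m-2,m,m-1$ respectively, and $D_0,D_1$ contain only tangential derivatives.

Evaluate principal symbols at a null covector $\zeta\ne0$ at $p$. The symbol of $P$ vanishes there, while $\zeta(Y)^m\ne0$. Thus at $p$ either $D_0$ has order exactly $m$ or $D_1$ has order exactly $m-1$. The functional
$$(u\circ\gamma)^{(m)}(t_0)=(D_0u+D_1\partial_0u)(p)$$
therefore has order at least $m-1$ in the data. This is a contradiction for $m=r+2$. Now use (3). ∎

## 4. Proof of Theorem 1 and Corollary 2

**Proposition 10.** Let $\mathcal L$ be admissible, $g\in\mathcal D$ real, $m\ge1$ and $\varepsilon>0$. Let either $X=\mathsf H$ and $n\ge0$, or $X\in\{\mathsf H_{\rm q},\mathsf H_{\rm pq}\}$ and $n=1$. Then
$$G=\bigl\{\omega\in X:\ q_m^\omega\bigl(\Phi(h)-\Phi(g)^n\bigr)<\varepsilon\text{ for some }h\in\mathcal L\bigr\}$$
is open and dense in $X$.

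*Proof.* Openness follows from Lemma 6(a). Let $\mathcal U\subset X$ be an open neighbourhood of a state $\omega$. By Lemma 7 we can fix $s\ne0$ with $\omega\circ\alpha_{s,g}\in\mathcal U$.

Take $f_j,\lambda_j,N$ from the definition of admissibility. Choose $m'\ge m(n+1)$ such that $K_{m'}$ contains the supports of $g$ and of all $f_j$.

*Step 1: the size of the perturbation.* For $B\in\mathcal B_{m'}$,
$$\|B\Phi(f_j)\Omega\|^2\le\|\Phi(f_j)\Omega\|\,\|B^*B\Phi(f_j)\Omega\|\le\|\Phi(f_j)\Omega\|\;q^\omega_{2m'}(\Phi(f_j)). \tag{8}$$
The first factor is rapid by (A2). The second grows at most polynomially, by (A1) and Lemma 6(b) applied to the real and imaginary parts of $f_j$. Hence
$$\delta_j:=\Bigl(q_{m'}^\omega(\Phi(f_j))+|E(f_j,g)|+e^{-\lambda_j}\Bigr)^{1/2}$$
is positive and rapid. Define the real test functions
$$k_j=g+\delta_j(f_j+\bar f_j).$$
By (A1), $k_j\to g$ in $\mathcal D$. Put $\alpha_j=\alpha_{s,k_j}$ and $\omega^j=\omega\circ\alpha_j$. By Lemma 7, $\omega^j\to\omega\circ\alpha_{s,g}$ in $X$. So $\omega^j\in\mathcal U$ for large $j$.

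*Step 2: the local operator.* Since $E(f_j,f_j)=0$,
$$c_j:=E(f_j,k_j)=E(f_j,g)+\delta_jE(f_j,\bar f_j).$$
By (A3), for large $j$,
$$|c_j|\ge\delta_j\lambda_j^{-N}-\delta_j^2\ge\tfrac12\delta_j\lambda_j^{-N}.$$
Put $h_j=f_j/(sc_j)\in\mathcal L$. Then $sE(h_j,k_j)=1$, so (2) gives the exact identity
$$\alpha_j\bigl(\Phi(h_j)-\Phi(k_j)^n\bigr)=\Phi(h_j). \tag{9}$$
The right side is small:
$$q_{m'}^\omega(\Phi(h_j))\le\frac{\delta_j^2}{|s||c_j|}\le\frac{2\delta_j\lambda_j^N}{|s|}\longrightarrow0. \tag{10}$$

*Step 3: the estimate in the perturbed state.* The norms $|k_j|$ are bounded, and $|E(b,k_j)|\le2|b||k_j|$. So for $B\in\mathcal B_m$, the element $\alpha_j(B)$ is a linear combination of at most $2^m$ elements of $\mathcal B_{m'}$, with coefficients bounded independently of $j$ and $B$. Consequently, for every $A\in\mathcal A$,
$$q_m^{\omega^j}(A)=\sup_{B\in\mathcal B_m}\|\alpha_j(B)\alpha_j(A)\Omega\|\le C\,q^\omega_{m'}(\alpha_j(A)).$$
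With (9) and (10), this yields
$$q_m^{\omega^j}\bigl(\Phi(h_j)-\Phi(k_j)^n\bigr)\to0.$$
Finally, telescoping, Lemma 6(b) and the convergence of $\omega^j$ give
$$q_m^{\omega^j}\bigl(\Phi(k_j)^n-\Phi(g)^n\bigr)\le C'|k_j-g|\to0.$$
Thus $\omega^j\in G\cap\mathcal U$ for large $j$. ∎

**Proof of Theorem 1.** The space $X$ is non-empty and Polish by (F1) and Lemma 5. Choose countably many sets $S$ such that every $S$ in the theorem contains one of them of the same kind. For example, take a countable base of $M$ and the segments with rational parameter endpoints. Their spaces $\mathcal L_S$ are admissible by Lemmas 8 and 9.

Intersect the sets of Proposition 10 over these $S$, all $g\in\mathcal G$, all $m$, all $\varepsilon=1/l$ and all permitted $n$. By Baire's theorem the intersection is a dense $G_\delta$ in $X$.

Fix $\omega$ in it, and take closures in $\mathcal A$ with respect to the seminorms $q_m^\omega$. For every $S$, every permitted $n$ and every $g\in\mathcal G$,
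$$\Phi(g)^n\in\overline{\Phi(\mathcal L_S)}. \tag{11}$$
By Lemma 6(b), this extends to all real $g\in\mathcal D$.

(b) By the commutation relations, symmetrised products of fields span $\mathcal A$. By polarisation, so do the powers $\Phi(g)^n$ with $g$ real and $n\ge0$. For $X=\mathsf H$, (11) therefore gives $\overline{\Phi(\mathcal L_S)}=\mathcal A$.

(a) We use (11) only for $n=1$. By Lemma 6(c), the subspace $\mathcal J=\overline{\mathcal A(S)}$ is invariant under left multiplication by $\mathcal A(S)$. It contains $1$.

Suppose that $\mathcal J$ contains all monomials of degree at most $r$, and let $A$ be a monomial of degree $r$. For $h\in\mathcal L_S$,
$$A\Phi(h)=\Phi(h)A+[A,\Phi(h)]\in\mathcal J,$$
because the commutator has lower degree. Letting $\Phi(h)\to\Phi(g)$ and using Lemma 6(c) gives $A\Phi(g)\in\mathcal J$. By induction, $\mathcal J=\mathcal A$. ∎

**Proof of Corollary 2.** Let $\omega$ be quasifree and satisfy Theorem 1(a). Suppose that a vector $\Xi$ is orthogonal to $e^{it\Phi(f)}\Omega$ for all real $t$ and all real $f\in\mathcal L_O$. Differentiating at $t=0$ shows that $\Xi$ is orthogonal to all $\Phi(f)^n\Omega$. These span $\mathcal A(O)\Omega$, so $\Xi=0$. Thus $\Omega$ is cyclic for the von Neumann algebra of $O$. Cyclicity for a causally disjoint region makes it separating.

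For the approximation statement, add the norm distance on the Weyl algebra to a complete metric for $\mathsf H_{\rm pq}$. The new metric is complete, because both kinds of convergence imply convergence on Weyl operators. The sets $G$ remain open.

They also remain dense. For $n=1$, the Weyl relations show that $\alpha_{s,k}$ is implemented by the unitary $\exp(-is\Phi(k)^2/2)$. Hence
$$\|\omega\circ\alpha_{s,k}-\omega\|\le|s|\,\|\Phi(k)^2\Omega\|=\sqrt3\,|s|\,\omega_2(k,k).$$
In the proof of Proposition 10 we may take $s$ as small as we wish, and $k_j\to g$. So that proof applies to the finer topology, and Baire's theorem applies as before.

Finally, pure states of a $C^*$-algebra at norm distance less than 2 have unitarily equivalent GNS representations. ∎

**Remark.** "Generic" cannot be replaced by "all". Take real $a,b$ with $E(a,b)=1$ and with supports causally disjoint from a non-empty open set $O$. Put
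$$x_f=E(f,b),\qquad y_f=-E(f,a),\qquad \Pi f=f-x_fa-y_fb.$$
Then
$$w'(f,h)=w(\Pi f,\Pi h)+\tfrac12(x_f-iy_f)(x_h+iy_h)$$
is a positive bisolution with commutator $iE$, and $w'-w$ is smooth. In the quasifree Hadamard state that it defines, $\Phi(a+ib)\Omega=0$. Since $\Phi(a+ib)$ commutes with $\mathcal A(O)$, the non-zero vector $\Phi(a-ib)\Omega$ is orthogonal to $\mathcal A(O)\Omega$.

## 5. The Dirac field

We recall the standard description [SV, GS]. The causal propagator defines a positive semidefinite Hermitian form $(f,h)$ on test spinors, antilinear in $f$. Let $\mathfrak h$ be the associated Hilbert space. The field algebra is generated by bounded operators $\psi(f)$, antilinear in $f$, with
$$\{\psi(f),\psi(h)^*\}=(f,h),\qquad\{\psi(f),\psi(h)\}=0.$$

Gauge-invariant quasifree states correspond to operators $0\le Q\le1$ on $\mathfrak h$. With $Q_+=Q$ and $Q_-=1-Q$,
$$\|\psi(f)^*\Omega\|=\|Q_+^{1/2}f\|,\qquad\|\psi(f)\Omega\|=\|Q_-^{1/2}f\|.$$
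The state is pure exactly when $Q$ is a projection [PS]. It is Hadamard when the kernels of the forms $(\cdot,Q_\pm\cdot)$ have wave front sets $\pm\mathcal C$. Pure Hadamard states exist, because the deformation argument of [MV] and [GS, §7] transports an ultrastatic vacuum to $M$.

Two Hadamard operators $Q$ differ by a smooth kernel, since $\mathcal C\cap-\mathcal C=\emptyset$. The topology in Theorem 3 is $C^\infty$ convergence of these differences.

**Proof of Theorem 3.** The conditions $0\le Q\le1$ are closed, so the Hadamard operators form a Polish space. Let $\mathcal G$ now be a countable dense set of test spinors. The operator $Q$ is a projection exactly when
$$(g,Qg)-\|Qg\|^2<1/l\qquad\text{for all }g\in\mathcal G,\ l\ge1.$$
These conditions are open, because $\|Qg\|$ is lower semicontinuous in $Q$. So the pure states also form a Polish space. Let $X$ be either space.

Fix a non-empty open set $O$, a test spinor $g$, a number $\varepsilon>0$ and a sign. We claim that the open set
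$$\{Q\in X:\ \|Q_\pm^{1/2}(h-g)\|<\varepsilon\text{ for some test spinor }h\text{ supported in }O\} \tag{12}$$
is dense. We may assume $\|g\|\ne0$.

Fix $Q\in X$. Apply the proof of Lemma 8 to the spinors $\chi e^{\pm i\xi\cdot x}e_a$, where $(e_a)$ is a local frame and $\xi\in\Gamma$. Their $Q_\pm^{1/2}$ norms are rapid. For at least one $a$, their $Q_\mp^{1/2}$ norms are not. We obtain $f_j$ supported in $O$ and satisfying (A1), with
$$\|Q_\pm^{1/2}f_j\|\text{ and }(g,f_j)\text{ rapid},\qquad\|f_j\|^2\ge\lambda_j^{-N}.$$

For a test spinor $k$ with $\|k\|\ne0$, define the unitary
$$U_{s,k}f=f+(e^{is}-1)\frac{(k,f)}{\|k\|^2}\,k.$$
The functionals $(k,\cdot)$ and $(k,Q\,\cdot)$ have smooth kernels that depend continuously on $k$. So $U_{s,k}^*QU_{s,k}$ lies in $X$ and depends continuously on $(s,k)$.

Given an open neighbourhood $\mathcal U$ of $Q$, fix $s\in(0,\pi)$ with $U_{s,g}^*QU_{s,g}\in\mathcal U$. Put
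$$\delta_j=\bigl(\|Q_\pm^{1/2}f_j\|+|(g,f_j)|+e^{-\lambda_j}\bigr)^{1/2},\qquad k_j=g+\delta_jf_j,$$
and let $U_j=U_{s,k_j}$ and $Q^j=U_j^*QU_j$. Then $k_j\to g$ as test spinors. For large $j$ we have $Q^j\in\mathcal U$ and $|(k_j,f_j)|\ge\frac12\delta_j\lambda_j^{-N}$. Set
$$h_j=\frac{e^{is}\|k_j\|^2}{(e^{is}-1)(k_j,f_j)}\,f_j .$$
Then $U_jh_j=h_j+e^{is}k_j$ and $U_jk_j=e^{is}k_j$, so $U_j(h_j-k_j)=h_j$. Hence
$$\|(Q^j_\pm)^{1/2}(h_j-g)\|\le\|Q_\pm^{1/2}h_j\|+\|k_j-g\|\le C\delta_j\lambda_j^N+\delta_j\|f_j\|\to0.$$
This proves the claim.

Intersect the sets (12) over a countable base of regions, all $g\in\mathcal G$, all $\varepsilon=1/l$ and both signs. Consider a state in the resulting dense $G_\delta$. Write $\psi^\#$ for either $\psi$ or $\psi^*$. For every $O$ and $g$, the vector $\psi^\#(g)\Omega$ is a limit of vectors $\psi^\#(h)\Omega$ with $h$ supported in $O$.

Let $\mathcal K$ be the closed subspace generated from $\Omega$ by the field algebra of $O$. Suppose that it contains $A\Omega$ for all monomials $A$ of degree at most $r$. For such $A$ and for $h$ supported in $O$,
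$$A\psi^\#(h)\Omega=\pm\psi^\#(h)A\Omega+(\text{monomials of degree}<r)\,\Omega\in\mathcal K.$$
Since $A$ is bounded, $A\psi^\#(g)\Omega\in\mathcal K$ for all $g$. By induction, $\mathcal K$ is the whole GNS space.

Even and odd elements create orthogonal vectors from $\Omega$. Projecting onto the even subspace therefore proves the assertion for the even subalgebra. ∎

## 6. Fields without commutation relations

Let $\Phi(f)$ be operators on a dense invariant domain $D$ of a separable Hilbert space $\mathcal H$. Here $f$ ranges over the test sections of a complexified real vector bundle on $M$, the map $f\mapsto\Phi(f)$ is linear, and $\Phi(\bar f)\subset\Phi(f)^*$. For $\Xi,\Xi'\in D$, put
$$W_n^{\Xi,\Xi'}(f_1,\dots,f_n)=\langle\Xi,\Phi(f_1)\cdots\Phi(f_n)\Xi'\rangle.$$
We make two assumptions.

- **(W1)** The $W_n^{\Xi,\Xi'}$ are distributions with wave front set in a closed cone $\Lambda_n$. Both $\Lambda_n$ and a bound for the order on each compact set can be chosen independently of $\Xi,\Xi'$.
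- **(W2)** For every non-empty open $O$ there are $f_j$ supported in $O$ and $\lambda_j\to\infty$ satisfying (A1), and numbers $c_j\ge\lambda_j^{-N}$ for some $N$, such that for all $\Xi\in D$,
$$\|\Phi(f_j)\Xi\|\text{ is rapid},\qquad c_j^{-1}\Phi(f_j)\Phi(\bar f_j)\Xi\to\Xi\text{ weakly}.$$

The first half of (W2) is a microlocal spectrum condition. The second says that the identity dominates the product of two fields at high frequency.

**Theorem 4.** Assume (W1) and (W2). For every $\Omega\in D$ and $\varepsilon>0$, there is a vector $\Psi$ in the graph completion of $D$ such that:

1. $\|\Psi-\Omega\|\le\varepsilon$;
2. each $W_n^{\Psi,\Psi}$ is a distribution with wave front set in $\Lambda_n$;
3. for every non-empty open $O$, the space $\{\Phi(f)\Psi:\operatorname{supp}f\subset O\}$ is dense in $\mathcal H$.

*Proof.* The distributions on $M^n$ that obey the bounds in (W1) form a Fréchet space $\mathcal F_n$. Its seminorms are dual $C^r$ norms on compact sets and countably many of Hörmander's conic seminorms. Each has the form $\sup_F|W(F)|$, with $F$ ranging over a set of test sections. List these seminorms, for all $n\ge0$, as $p_1,p_2,\dots$. Write $p_l(\Xi,\Xi')$ for $p_l(W_n^{\Xi,\Xi'})$.

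Apply the Banach–Steinhaus theorem for linear and bilinear forms on Fréchet spaces. It shows that
$$p_l(\Phi(f)\Xi,\Xi'),\qquad p_l(\Xi',\Phi(f)\Xi),\qquad p_l(\Phi(f)\Xi,\Phi(f)\Xi)^{1/2}$$
are bounded by $C\|f\|_{C^r}$ when $f$ is supported in a fixed compact set. Here $C,r$ may depend on $l,\Xi,\Xi'$ and that set.

Consequently, if $\Theta=\rho_j\Phi(\bar f_j)\Xi$ with $\rho_j$ rapid, then $p_l(\Theta,\Theta)$, $p_l(\Theta,\Xi')$ and $p_l(\Xi',\Theta)$ tend to zero as $j\to\infty$. Note also that for each polynomial $A$ in the fields,
$$\|A\Theta\|^2\le C_A\max_{l\le l_A}p_l(\Theta,\Theta)\qquad(\Theta\in D). \tag{13}$$

Let $(O_i,\Xi_i)_{i\ge1}$ list each pair from a countable base of regions and a countable norm-dense subset of $D$ infinitely often. Start with $\Psi_0=\Omega$. Given $\Psi_{i-1}\in D$, take the sequence fixed for $O_i$ in (W2) and put
$$\delta_j=\bigl(\|\Phi(f_j)\Psi_{i-1}\|+e^{-\lambda_j}\bigr)^{1/2},\qquad h_i=\delta_j^{-1}f_j,\qquad\Theta_i=\delta_jc_j^{-1}\Phi(\bar f_j)\Xi_i.$$
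Both $\delta_j$ and $\delta_j/c_j$ are rapid. We can therefore choose $j=j(i)\ge i$ so large that
$$\|\Phi(h_i)\Psi_{i-1}\|\le2^{-i},\qquad\|\Theta_i\|\le\varepsilon2^{-i},\qquad\|\Phi(h_l)\Theta_i\|\le2^{-i}\quad(l<i),$$
$$p_l(\Theta_i,\Theta_i)+p_l(\Theta_i,\Psi_{i-1})+p_l(\Psi_{i-1},\Theta_i)\le4^{-i}\qquad(l\le i).$$
Set $\Psi_i=\Psi_{i-1}+\Theta_i$.

By (13), the sequence $\Psi_i$ converges in the graph topology to a vector $\Psi$, which satisfies assertion 1. The distributions $W_n^{\Psi_i,\Psi_i}$ form a Cauchy sequence in $\mathcal F_n$, which gives assertion 2.

Splitting $\Psi=\Psi_{i-1}+\Theta_i+\sum_{l>i}\Theta_l$ yields
$$\bigl\|\Phi(h_i)\Psi-c_{j(i)}^{-1}\Phi(f_{j(i)})\Phi(\bar f_{j(i)})\Xi_i\bigr\|\le2^{1-i}.$$
Along the indices with $(O_i,\Xi_i)=(O,\Xi)$, (W2) now gives $\Phi(h_i)\Psi\to\Xi$ weakly. The norm closure of a linear subspace is weakly closed, so assertion 3 follows. ∎

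**Linear fields of any spin.** The assumptions hold on the polynomial domain of any quasifree Bose or Fermi state whose two-point function has wave front set $\mathcal C$.

For (W1), Wick's theorem writes $W_n^{\Xi,\Xi'}$ as a sum of tensor products of the two-point function and smooth sections. In particular one may take $\Lambda_2=\mathcal C$.

For (W2), take $f_j$ from the proof of Lemma 8, applied in a local frame. Let $c_j$ be the scalar (anti)commutator of $\Phi(f_j)$ and $\Phi(\bar f_j)$, so that $c_j\ge\lambda_j^{-N}$. Moving $\Phi(f_j)$ to the right and using the first inequality in (8) shows that $\Phi(f_j)\Xi$ is rapid. The same inequality shows that
$$\Phi(f_j)\Phi(\bar f_j)\Xi-c_j\Xi=\pm\Phi(\bar f_j)\Phi(f_j)\Xi$$
is rapid.

Theorem 4 thus gives Hadamard states with the full Reeh–Schlieder property for, among others, the Proca and Majorana fields. For interacting fields, (W1) and (W2) remain hypotheses; I do not verify them in any interacting model.

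## References

- [BGP] C. Bär, N. Ginoux, F. Pfäffle, *Wave Equations on Lorentzian Manifolds and Quantization*, EMS, 2007.
- [D] C. Dappiaggi, *Remarks on the Reeh–Schlieder property for higher spin free fields on curved spacetimes*, arXiv:1102.5270.
- [DH] J. J. Duistermaat, L. Hörmander, *Fourier integral operators II*, Acta Math. 128 (1972).
- [DM] J. Dixmier, O. Maréchal, *Vecteurs totalisateurs d'une algèbre de von Neumann*, Commun. Math. Phys. 22 (1971).
- [F1] C. J. Fewster, *A general worldline quantum inequality*, Class. Quantum Grav. 17 (2000).
- [F2] C. J. Fewster, *The split property for locally covariant quantum field theories in curved spacetime*, arXiv:1501.02682.
- [FNW] S. A. Fulling, F. J. Narcowich, R. M. Wald, *Singularity structure of the two-point function in quantum field theory in curved spacetime II*, Ann. Phys. 136 (1981).
- [G] C. Gérard, *Microlocal Analysis of Quantum Fields on Curved Spacetimes*, EMS, 2019, arXiv:1901.10175.
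- [GE] K.-G. Grosse-Erdmann, *Universal families and hypercyclic operators*, Bull. Amer. Math. Soc. 36 (1999).
- [GS] C. Gérard, T. Stoskopf, *Hadamard states for quantized Dirac fields on Lorentzian manifolds of bounded geometry*, arXiv:2108.11630.
- [GW] C. Gérard, M. Wrochna, *Analytic Hadamard states, Calderón projectors and Wick rotation near analytic Cauchy surfaces*, arXiv:1706.08942.
- [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- [HR] S. Hollands, W. Ruan, *The state space of perturbative quantum field theory in curved spacetimes*, Ann. Henri Poincaré 3 (2002).
- [KW] B. S. Kay, R. M. Wald, *Theorems on the uniqueness and thermal properties of stationary, nonsingular, quasifree states on spacetimes with a bifurcate Killing horizon*, Phys. Rep. 207 (1991).
- [MV] S. Murro, D. Volpe, *Intertwining operators for symmetric hyperbolic systems on globally hyperbolic manifolds*, Ann. Global Anal. Geom. 59 (2021).
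- [PS] R. T. Powers, E. Størmer, *Free states of the canonical anticommutation relations*, Commun. Math. Phys. 16 (1970).
- [R] M. J. Radzikowski, *Micro-local approach to the Hadamard condition in quantum field theory on curved space-time*, Commun. Math. Phys. 179 (1996).
- [RS] H. Reeh, S. Schlieder, *Bemerkungen zur Unitäräquivalenz von Lorentzinvarianten Feldern*, Nuovo Cimento 22 (1961).
- [S1] J. A. Sanders, *Aspects of locally covariant quantum field theory*, PhD thesis, York, 2008, arXiv:0809.4828.
- [S2] K. Sanders, *On the Reeh–Schlieder property in curved spacetime*, Commun. Math. Phys. 288 (2009), arXiv:0801.4676.
- [S3] K. Sanders, *Equivalence of the (generalised) Hadamard and microlocal spectrum condition for (generalised) free fields in curved spacetime*, Commun. Math. Phys. 295 (2010), arXiv:0903.1021.
- [St] A. Strohmaier, *The Reeh–Schlieder property for quantum fields on stationary spacetimes*, arXiv:math-ph/0002054.
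- [SV] H. Sahlmann, R. Verch, *Microlocal spectrum condition and Hadamard form for vector-valued quantum fields in curved spacetime*, arXiv:math-ph/0008029.
- [SVW] A. Strohmaier, R. Verch, M. Wollenberg, *Microlocal analysis of quantum fields on curved spacetimes: analytic wavefront sets and Reeh–Schlieder theorems*, arXiv:math-ph/0202003.
- [SW] A. Strohmaier, E. Witten, *Analytic states in quantum field theory on curved spacetimes*, arXiv:2302.02709; *The timelike tube theorem in curved spacetime*, arXiv:2303.16380.
- [V] R. Verch, *Antilocality and a Reeh–Schlieder theorem on manifolds*, Lett. Math. Phys. 28 (1993).
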